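\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Norm inflation for periodic water waves in 3D]{Norm inflation for multi-dimensional\\ periodic water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
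We show that small solutions of the gravity-capillary water waves system with a $2$ dimensional periodic interface do not satisfy almost global Sobolev bounds. For all $g\geq 0$, $\sigma>0$ and $s\geq 30$ there are smooth solutions whose $H^s$ norm grows from $\e$ to $1/\e$ in time $\e^{-4-O(1/s)}$, and growth by any fixed factor occurs in time $O(\e^{-4})$. Thus the long-time bounds of Ionescu--Pusateri and Feola--Montalto--Murgante cannot be continued to all orders, in contrast with the case of one dimensional interfaces.

The growth is a Fermi acceleration of short waves on an oscillating interface. The proof combines (1) a cycle of captures into two neighboring resonances of the geodesic flow, (2) a control lemma that produces the required resonant harmonics with free waves only, and (3) an area argument which shows that almost all of a wave packet survives each cycle.
\end{abstract}

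\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Free boundary Euler equations and water waves}
Consider an ideal irrotational fluid of infinite depth, lying below the graph of a function $h(\cdot,t)$ on $\T^2=(\R/2\pi\Z)^2$. Let $\phi$ be the trace of the velocity potential on this graph. With gravity $g\geq0$ and surface tension $\sigma>0$, the pair $u=(h,\phi)$ solves
\begin{equation}\label{WW}
\left\{\begin{aligned}
\partial_th&=G(h)\phi,\\
\partial_t\phi&=-gh+\sigma\dv\Big[\frac{\nabla h}{(1+|\nabla h|^2)^{1/2}}\Big]-\frac12|\nabla\phi|^2+\frac{(G(h)\phi+\nabla h\cdot\nabla\phi)^2}{2(1+|\nabla h|^2)},
\end{aligned}\right.
\end{equation}
where $G(h)$ is the Dirichlet--Neumann operator; see \cite{LannesBook}. This is the Hamiltonian system generated by
\[
\mathcal H(u)=\int_{\T^2}\Big[\frac12\phi\,G(h)\phi+\frac g2h^2+\sigma\big(\sqrt{1+|\nabla h|^2}-1\big)\Big]dx .
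\]
We take $h$ with mean zero and $\phi$ modulo constants, and we write $\HH^s$ for the space with norm
\[
\|u\|_s:=\|\langle\nabla\rangle h\|_{H^s}+\||\nabla|^{1/2}\phi\|_{H^s}.
\]
Solutions that do not depend on $x_2$ are called \emph{planar}. They are the waves with a one dimensional interface.

\subsection{Local and global regularity}
The Cauchy problem for \eqref{WW} is locally well-posed for data of any size \cite{ABZ,dPN,LannesBook}, and data of size $\e$ give solutions for a time of order $\e^{-1}$. On $\R^2$, small localized waves disperse and exist globally, as proved by Deng--Ionescu--Pausader--Pusateri \cite{DIPP}. Periodic waves do not decay, and one relies on normal forms instead.

\subsection{Long-time regularity on tori}
Normal form arguments lead to statements of the type
\begin{equation}\label{stab}
\|u(0)\|_s\leq\e\ll1\qquad\Longrightarrow\qquad \|u(t)\|_s\leq C\e\quad\text{for }0\leq t\leq c\,\e^{-\mathsf N}.
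\end{equation}
For one dimensional interfaces and almost all parameters, \eqref{stab} holds for \emph{every} $\mathsf N$, provided $s$ is large in terms of $\mathsf N$. This is the almost global existence theorem of Berti--Delort \cite{BD} for even data, and of Berti--Maspero--Murgante \cite{BMM} in general.

On $\T^2$ the small divisors are much worse. Ionescu--Pusateri \cite{IP}, motivated by the question of extending \cite{BD} to three dimensional fluids, proved \eqref{stab} with $s=30$ and any $\mathsf N<5/3$, for almost all $g/\sigma$. They left open whether this exponent can be improved. Feola--Montalto--Murgante \cite{FMM} recently reached $\mathsf N=2$, for large $s$ and almost all parameters, and this is the best Sobolev result known to us. For several semilinear equations on multi-dimensional tori all exponents $\mathsf N$ are attainable \cite{BFM}, and a weaker form of almost global existence holds on every compact manifold \cite{BBGI}. It is therefore natural to ask whether \eqref{stab} holds on $\T^2$ for every $\mathsf N$.

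In the opposite direction, large growth of Sobolev norms is known for the cubic Schr\"odinger equation on $\T^2$ \cite{CKSTT}, for a quasilinear fractional Schr\"odinger equation on the circle \cite{MM}, and for pure gravity waves with constant vorticity and a one dimensional interface \cite{LMMT}. These constructions rest on resonances of the linear dispersion relation. We know of no earlier result on large norm growth for small solutions of \eqref{WW} on $\T^2$ with $\sigma>0$.

\subsection{The main theorems}
The answer to the question above is negative, for all values of the parameters.

\begin{theorem}\label{Main}
Assume that $g\geq0$, $\sigma>0$ and $s\geq30$. There are constants $C,\e_0>0$, depending only on $g,\sigma,s$, with the following property. If $0<\e\leq\e_0$ and $2\leq A\leq\e^{-2}$, then \eqref{WW} has a $C^\infty$ solution on $\T^2\times[0,T]$ such that
\begin{equation}\label{main1}
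\|u(0)\|_s\leq\e,\qquad\|u(T)\|_s\geq A\e,\qquad T\leq C\e^{-4}A^{2/s}\log A .
\end{equation}
In particular, \eqref{stab} is false for every $\mathsf N>4$, and there are solutions that grow from size $\e$ to size $1/\e$ before time $\e^{-5}$.
\end{theorem}

The essential feature of \eqref{main1} is that the time does not become longer as $s$ increases. Together with \cite{FMM}, the theorem places the best exponent in \eqref{stab} in the interval $[2,4]$, for large $s$ and almost all $g/\sigma$. We do not determine this exponent. Nor do we prove that singularities form, or that the growth is typical. Our solutions come from special data, and they are smooth on $[0,T]$.

Theorem \ref{Main} follows from an instability criterion that requires no smallness. For a planar solution $u_0=(h_0,\phi_0)$ let
\begin{equation}\label{defL}
L(t):=\frac1{2\pi}\int_\T\sqrt{1+(\partial_1h_0)^2}\,dx_1,\qquad\ell(t):=L(t)^2 .
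\end{equation}
We say that $\ell$ has \emph{$m$ peaks of height $\delta$} in $[0,T]$ if there are times
\[
0\leq T_1^-<T_1<T_1^+\leq T_2^-<\dots<T_m^+\leq T\qquad\text{with}\qquad\ell(T_j)-\ell(T_j^\pm)\geq\delta .
\]

\begin{theorem}\label{Crit}
Assume that $s\geq8$ and $K\geq1$. There is $c=c(\sigma,s,K)>0$ with the following property. Let $u_0$ be a smooth planar solution on $[0,T]$ with $|\partial_1h_0|\leq K$, and assume that $\ell$ has $m\geq1$ peaks of height $\delta>0$. Then for every $\rho>0$ there is a smooth solution $u$ on an interval $[0,T'']$, $T''\leq T$, such that
\[
\|u(0)-u_0(0)\|_s\leq\rho,\qquad\|u(T'')-u_0(T'')\|_s\geq c\,\rho\,e^{cm\delta^2}.
\]
\end{theorem}

\begin{corollary}\label{Cor}
Let $s\geq8$, and let $u_0\in C(\R:\HH^{s+1})$ be a time-periodic planar solution whose length $L$ is not constant. For all $0<\rho<R$ there is a smooth solution that is $\rho$-close to $u_0$ in $\HH^s$ at time $0$, and at distance at least $R$ from $u_0$ at some time $t\lesssim\log(2R/\rho)$.
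\end{corollary}

The corollary applies, with $s=8$, to the small standing waves of Alazard--Baldi \cite{AB}.

\subsection{Main ideas and sketch of the proof}

\subsubsection{An acceleration cycle}
A wave packet of very high frequency travels rapidly along geodesics of the interface. Its wave action is conserved, so its $\HH^s$ norm is proportional to the power $s+3/4$ of its frequency. A planar interface is a flat torus, one of whose sides has the oscillating length $2\pi L(t)$. On this torus the momentum $\xi$ of the packet is constant, but the direction of its velocity oscillates with $L$.

Now add a tiny harmonic $e^{ik\cdot X}$ to the metric. When the velocity becomes orthogonal to $k$, the packet may be trapped. Its direction then freezes, and $\xi$ moves parallel to $k$. Alternating free and trapped motion between two neighboring resonances $k_+$ and $k_-$ multiplies $|\xi|$ by $1+c\delta^2$ for each peak of $\ell$. For small standing waves $\delta\approx\e^2$, which explains the time $\e^{-4}$. The harmonics can be arbitrarily weak, because the packet can be arbitrarily fast. This is why the time does not increase with $s$.

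\subsubsection{Capture without loss}
The gain per cycle is small, so almost the whole packet must be captured every time. An ordinary passage through a weak resonance captures very little. We arrange instead that the harmonic has a simple zero just when the packet arrives. The resonant island then grows like the square root of time, faster than it drifts, and it absorbs an entire band of momenta. A second zero, with a small slope, releases the packet.

\subsubsection{The full system}
There is no external force in \eqref{WW}, so the harmonics must be generated by free waves. We add fine planar ripples to $u_0$, which keep the interface intrinsically flat. Oblique waves beat against these ripples, and we show that the beats can be given any prescribed zeros and slopes.

The relevant times are far beyond the range in which wave packets follow individual rays. We use only a phase space measure with bounded density, and curves that this measure cannot cross.

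\subsubsection{Sources}
Capture into resonance, and its description by areas, go back to Neishtadt \cite{Nei} and Henrard \cite{Hen}. The closest classical model known to us is the oscillating rectangular billiard studied by Itin--Neishtadt \cite{IN}. Exponential acceleration by switching between adiabatic invariants appears in \cite{GT,GRT}. Deducing nonlinear instability from linear growth at high frequency is an idea used by Koch \cite{Koch} for the Euler equations. We also use the linearization of Lannes \cite{Lannes}, a symmetrization as in \cite{ABZ}, phases of the type introduced in \cite{AB}, and a resonant normal form in the spirit of \cite{BLM}.

\subsection{Organization}
Section \ref{S2} constructs the acceleration cycle, states the main proposition, and derives the theorems from it. Section \ref{S3} reduces the linearized system to a scalar equation. Section \ref{S4} proves the control lemma. Section \ref{S5} sets up the normal form and the phase space measure, and Section \ref{S6} follows this measure through the resonances.

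\section{Definitions, lemmas, and the main proposition}\label{S2}

After rescaling $t$ and $\phi$ we may assume that $\sigma=1$. A function has \emph{transverse frequency} $l$ if it is of the form $e^{ilx_2}f(t,x_1)$.

\subsection{Standard facts}
Write \eqref{WW} as $\partial_tu=\mathcal X(u)$. We use the following parts of the local theory; see \cite{ABZ,dPN,LannesBook}, whose proofs apply equally on the torus.
\begin{itemize}
\item[(L1)] For $s\geq5$, data in $\HH^s$ generate a unique maximal solution. It conserves $\mathcal H$, it is smooth if the data are smooth, and it continues as long as $\|u\|_5$ is bounded.
\item[(L2)] If a solution exists in $\HH^s$ on $[0,T]$, then so do all solutions with data close to its data in $\HH^s$. They depend continuously on the data in $C([0,T]:\HH^{s'})$, for $s'<s$. Near a smooth solution the dependence is smooth with loss of derivatives: given $r,k$ there is $r'$ such that the flow map has $k$ bounded derivatives from a neighborhood of the data in $\HH^{r'}$ to $C^k([0,T]:\HH^r)$.
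\item[(L3)] The map $\mathcal X:\HH^5\to\HH^3$ is smooth, and its derivatives are bounded on bounded sets.
\end{itemize}
The smooth dependence in (L2) is obtained by differentiating the equations and using the energy estimates for the linearized system.

Pseudodifferential operators are classical, with symbols that expand in homogeneous terms whose degrees decrease in steps of $1/2$. We set $\JJ=(1+|\nabla h|^2)^{1/2}$, and we let $\gamma=dx^2+dh^2$ be the metric of the interface. For smooth $h$, the operator $G(h)$ is symmetric and pseudodifferential. Its symbol is $\JJ|\xi|_\gamma$ modulo terms of order $0$, and it depends smoothly on $h$.

\subsection{The reference path}
Let $u_0$ be as in Theorem \ref{Crit}, so that $1\leq\ell\leq1+K^2$. In the coordinates
\begin{equation}\label{defX}
X_1=\frac1{L}\int_0^{x_1}\JJ\,dx_1',\qquad X_2=x_2,
\end{equation}
the metric of its interface is $\ell(t)\,dX_1^2+dX_2^2$. For $\xi\in(0,\infty)^2$ define
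\[
p_0(t,\xi):=\big(\xi_1^2/\ell(t)+\xi_2^2\big)^{3/4},\qquad\omega(t,\xi):=\ell(t)\,\xi_2/\xi_1 .
\]
For $n\in\Z^2$ we have
\begin{equation}\label{res}
n\cdot\nabla_\xi p_0=\tfrac32\,p_0^{-1/3}\,\ell^{-1}\xi_1\,(n_1+n_2\,\omega).
\end{equation}
So $n$ is resonant exactly when $\omega$ equals the \emph{slope} $\omega_n:=-n_1/n_2$.

Let $Q\geq3$ be the least integer with $Q(Q+2)\geq8(1+K^2)/\delta$, and put
\[
k_+:=(Q+1,-Q),\qquad k_-:=(Q+2,-Q-1),\qquad\mathcal N:=\{k_+,\,k_-,\,2k_+,\,2k_-,\,k_++k_-\}.
\]
Let $\omega_-<\omega_0<\omega_+$ be the slopes of $k_-$, $k_++k_-$ and $k_+$. The ratio $\kappa:=\omega_+/\omega_-$ equals $1+1/(Q(Q+2))$, hence
\begin{equation}\label{kappa}
\kappa-1\gtrsim_K\delta,\qquad(\kappa-1)(1+K^2)\leq\delta/8 .
\end{equation}
The vectors $k_\pm$ form a basis of $\Z^2$. Every $n$ with slope in $[\omega_-,\omega_+]$ is therefore of the form $\pm(ik_++jk_-)$, with integers $i,j\geq0$. Since $Q\geq3$, such a vector satisfies
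\begin{equation}\label{farey}
|n_2|\leq Q+1\ \Longrightarrow\ \pm n\in\{k_+,k_-\},\qquad\quad|n_2|\leq2Q+2\ \Longrightarrow\ \pm n\in\mathcal N .
\end{equation}

\begin{definition}
An \emph{admissible path} is a continuous map $\xi^*:[0,T']\to(0,\infty)^2$, $T'<T$, with the following properties. Write $\omega^*(t)=\omega(t,\xi^*(t))$. Finitely many \emph{transition times} divide $[0,T']$ into closed intervals that are alternately \emph{free} and \emph{trapped}, the first and the last being free.
\begin{itemize}
\item On a free interval $\xi^*$ is constant, $\omega^*\in(\omega_-,\omega_+)$ except at the transition times, and $\dot\ell\neq0$ whenever $\omega^*$ is rational.
\item On a trapped interval of type $\pm$ we have $\omega^*=\omega_\pm$, and $\xi^*$ moves parallel to $k_\pm$.
\item The numbers $\omega^*(0)$ and $\omega^*(T')$ are irrational.
\end{itemize}
\end{definition}

\begin{lemma}\label{path}
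If $m\geq3$, there is an admissible path with
\begin{equation}\label{gain}
|\xi^*(0)|=1,\qquad|\xi^*(T')|\geq ce^{cm\delta^2},\qquad c=c(K)>0 .
\end{equation}
Every smooth function sufficiently close to $\ell$ in $C^1$ also has such a path, with the same $Q$. Its transition times, and the times at which $\omega^*=\omega_0$, can be taken as close as we like to those for $\ell$.
\end{lemma}

\begin{proof}
For $2\leq j\leq m$ choose levels $\ell_j,\ell_j'$ with
\[
\ell(T_j)-\ell_j\in(7\delta/8,\delta),\qquad\ell(T_j)-\ell_j'\in(\delta/4,3\delta/8).
\]
By Sard's theorem we may assume that no rational multiple of $\ell_j$ or $\ell_j'$ is a critical value of $\ell$. By \eqref{kappa}, both $\kappa\ell_j$ and $\kappa\ell_j'$ are smaller than $\ell(T_j)$. So $(T_j^-,T_j)$ contains an \emph{ascent}, an interval on which $\ell$ goes from $\ell_j$ to $\kappa\ell_j$ and stays strictly between these values in the interior. Likewise $(T_j,T_j^+)$ contains a \emph{descent} from $\kappa\ell_j'$ to $\ell_j'$.

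On a free interval $\omega^*$ is proportional to $\ell$. Start the path freely, with $\omega^*(0)\in(\omega_-,\omega_+)$ generic in the same sense. Since $\ell$ varies by a factor larger than $\kappa$ on $[0,T_1]$, the function $\omega^*$ reaches $\omega_-$ or $\omega_+$ before time $T_1$. From then on, let the path be free on the ascents and descents, and trapped otherwise. The first ascent is omitted if $\omega_+$ is reached first. Each ascent takes $\omega^*$ from $\omega_-$ to $\omega_+$, and each descent takes it back. We stop at a time $T'$ in the last descent at which $\omega^*$ is irrational.

On a trapped interval the quantity
\[
\mathcal I:=\log(\xi_1^*+\omega_\pm\xi_2^*)=\log\xi_1^*+\log(1+\omega_\pm^2/\ell)
\]
is constant, and it differs from $\log|\xi^*|$ by a bounded amount. Across an ascent $\mathcal I$ changes by $\mathcal G(\ell_j)$, and across a descent by $-\mathcal G(\ell_j')$, where
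\[
\mathcal G(x):=\log\frac{x+\omega_+\omega_-}{x+\omega_-^2},\qquad-\mathcal G'(x)=\frac{\omega_-(\omega_+-\omega_-)}{(x+\omega_+\omega_-)(x+\omega_-^2)}\gtrsim_K\delta .
\]
Since $\ell_j'-\ell_j\geq\delta/2$, each of the peaks $3\leq j\leq m-1$ increases $\mathcal I$ by at least $c\delta^2$. This gives \eqref{gain}.

The times in the last assertion are transversal crossings of levels of $\ell$. They persist under small $C^1$ perturbations of $\ell$ and small changes of the levels.
\end{proof}

\subsection{The main proposition}

\begin{proposition}\label{MainProp}
Assume the hypotheses of Theorem \ref{Crit}, with $m\geq3$, and let $\rho'>0$. There are a time $T'<T$, an integer $N$, and for all small $\eta>0$ a solution $u^\eta$ of \eqref{WW} on $[0,T]$ and a real solution $w^\eta$ of the system linearized at $u^\eta$, with the following properties. The family $u^\eta$ is bounded in $C^\infty$, and $\|u^\eta(t)-u_0(t)\|_s\leq\rho'$ on $[0,T]$. With $\hbar=\eta^{2N}$,
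\begin{equation}\label{mp}
\|w^\eta(0)\|_s\leq1,\qquad\|w^\eta(T')\|_s\geq ce^{cm\delta^2},\qquad\sup_{t\in[0,T]}\|w^\eta(t)\|_r\lesssim_r\hbar^{s-r}\quad(r\geq0).
\end{equation}
The constant $c>0$ depends only on $s$ and $K$, and the implied constants do not depend on $\eta$.
\end{proposition}

We show now that this proposition implies the results in the introduction. We use the fact, proved in Lemma \ref{scalar}, that the linearized flows at $u^\eta$ are bounded on $\HH^3$ uniformly in $\eta$.

\begin{proof}[Proof of Theorem \ref{Crit}]
For $m\leq2$ the claim holds with $T''=0$ if $c$ is small. For $m\geq3$ let $\Theta$ be the lower bound in \eqref{mp}, and set $R=\rho\Theta/8$ and $\rho'=\min(\rho/2,R)$. Let $\widetilde u^\eta$ be the solution with data $u^\eta(0)+\frac\rho2w^\eta(0)$. It suffices to show that, for some $\eta$, the distance $\|\widetilde u^\eta-u_0\|_s$ reaches $R$ by time $T'$.

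Suppose that this never happens. By (L1), $\widetilde u^\eta$ exists on $[0,T']$, and $z=\widetilde u^\eta-u^\eta$ satisfies $\|z\|_s\leq2R$. Since $s\geq8$, interpolation gives $\|z\|_5^2\lesssim\|z\|_3^{6/5}$. By (L3) and Duhamel's formula,
\[
\big\|z(t)-\tfrac\rho2w^\eta(t)\big\|_3\lesssim\int_0^t\|z(t')\|_3^{6/5}\,dt' .
\]
A continuity argument shows that $\|z\|_3\lesssim\hbar^{s-3}$, so the left-hand side is $o(\hbar^{s-3})$. Project on frequencies at most $C_1/\hbar$, and use \eqref{mp} with $r=s+1$ for the remaining part of $w^\eta$. We obtain
\[
2R\geq\|z(T')\|_s\geq\tfrac\rho2\Theta-O(1/C_1)-o(1)\qquad\text{as }\eta\to0 .
\]
Since $\rho\Theta/2=4R$, this is false for large $C_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
The function $\ell$ has at least $cT-1$ peaks of a fixed height in $[0,T]$. By (L2), $u_0$ is a limit in $C([0,T]:\HH^s)$ of smooth planar solutions. Apply Theorem \ref{Crit} to one of them, with $T$ a large multiple of $\log(2R/\rho)$.
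\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $T=C_1\e^{-4}A^{2/s}\log A$. Let $u_0$ be the solution with $\phi_0(0)=0$ and $h_0(0)$ proportional to $\cos x_1$, normalized by $\|u_0(0)\|_s=\e/2$. It is planar and even. If $\|u_0\|_s$ reaches $A\e$ by time $T$, we are done. Otherwise $u_0$ exists on $[0,T]$. We have $\mathcal H(u)\approx\|u\|_0^2$ when $\|u\|_5\leq1$. Conservation of $\mathcal H$, interpolation and continuity then give
\[
\|u_0(t)\|_0\approx\e,\qquad\|u_0(t)\|_5\lesssim\e A^{5/s}\leq\e^{2/3}.
\]

Let $T_0$ be a large absolute constant, and consider any interval of length $3T_0$ in $[0,T]$. By (L3), on this interval $u_0$ differs by $O(\e^2A^{10/s})$ in $\HH^3$ from the solution of the linear system with the same data at the left endpoint. The first component of that solution is
\[
\sum_{j\geq1}a_j\cos(\Lambda_jt+\alpha_j)\cos(jx_1),\qquad\Lambda_j=\sqrt{gj+j^3}.
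\]
With $c_j=j^2a_j^2$, it follows that
\begin{equation}\label{ellf}
\ell(t)=\mathrm{const}+\tfrac14f(t)+O(\e^3A^{10/s}),\qquad f(t):=\sum_{j\geq1}c_j\cos(2\Lambda_jt+2\alpha_j).
\end{equation}
We have $\sum c_j\approx\e^2$ and $\sum j^{2s}c_j\lesssim A^2\e^2$. Hence the largest coefficient satisfies $c_i\gtrsim\e^2A^{-1/s}$. The error in \eqref{ellf} is $o(c_i)$, because $\e A^{11/s}\leq\e^{4/15}$.

Fix $0\leq\chi\in C_0^\infty(0,1)$ with integral $1$. The frequencies $0,\pm2\Lambda_j$ are at mutual distance at least $2$. Therefore
\[
\int\frac1{T_0}\chi\Big(\frac{t-t_0}{T_0}\Big)\big(1\pm\cos(2\Lambda_it+2\alpha_i)\big)f(t)\,dt=\pm\frac{c_i}2+O(c_iT_0^{-2}).
\]
The weight is nonnegative and has mass $1+O(T_0^{-2})$. So in every interval of length $T_0$ the function $f$ takes values above $c_i/4$ and below $-c_i/4$.

Consequently $\ell$ has $m=\lfloor T/(3T_0)\rfloor$ peaks of height $\delta\approx\e^2A^{-1/s}$. We apply Theorem \ref{Crit} with $\rho=\e/2$ and $K=1$. For large $C_1$ the resulting solution reaches distance $2A\e$ from $u_0$, and \eqref{main1} follows.
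\end{proof}

It remains to prove Proposition \ref{MainProp}. From now on, implied constants may depend on everything except the asymptotic parameters $q$ and $\eta$, unless we say otherwise.

\section{The linearized system and the scalar variable}\label{S3}

\subsection{Symmetrization}
Let $u=(h,\phi)$ be a smooth solution, and set
\[
B=\JJ^{-2}\big(G(h)\phi+\nabla h\cdot\nabla\phi\big),\qquad V=\nabla\phi-B\nabla h .
\]
For a variation $w=(\zeta,\widetilde\phi)$ put $\psi=\widetilde\phi-B\zeta$. By the shape derivative formula of \cite{Lannes}, the linearized system is
\begin{equation}\label{lin}
\partial_t\zeta=G\psi-\dv(V\zeta),\qquad\partial_t\psi=-V\cdot\nabla\psi-(\mathcal L+\mathfrak a)\zeta,
\end{equation}
where $G=G(h)$, $\mathcal L=-\dv(\JJ^{-1}\gamma^{-1}\nabla)$ and $\mathfrak a=g+\partial_tB+V\cdot\nabla B$. We consider \eqref{lin} without any condition on the means. The mean of $\zeta$ is conserved, and constants added to $\widetilde\phi$ play no role.

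\begin{lemma}\label{scalar}
There is an invertible real-linear change of unknown $w=\mathcal EW+\overline{\mathcal EW}$, with $W$ complex-valued, that transforms \eqref{lin} into
\begin{equation}\label{eqW}
\partial_tW+iPW=\mathcal R'W+\mathcal KW .
\end{equation}
Here $\mathcal E=(\mathcal E_1,\mathcal E_2)$ consists of pseudodifferential operators of orders $-1/4$ and $1/4$, and $\mathcal E_1$ has positive principal symbol. The operator $P$ is symmetric, with symbol $|\xi|_\gamma^{3/2}+V\cdot\xi$ modulo order $1/2$. The operator $\mathcal R'$ is pseudodifferential of order $-1/2$, and $\mathcal K$ is real-linear and smoothing.

The flows of \eqref{eqW} and of $\partial_t+iP$ are bounded on every $H^r$. For $r\geq0$,
\begin{equation}\label{equiv}
C_*^{-1}\|W\|_{H^{r+3/4}}-C\|W\|_{H^{r+1/2}}\leq\|w\|_r\leq C_*\|W\|_{H^{r+3/4}}+C\|W\|_{H^{r+1/2}},
\end{equation}
where $C_*$ depends only on $r$ and $\sup|\nabla h|$. All bounds are uniform for compact smooth families of solutions. If $u$ is planar, all operators commute with translations in $x_2$.
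\end{lemma}

\begin{proof}
Let $\mathcal D=1-\dv(\gamma^{-1}\nabla)$ and $\QQ=\JJ^{-1/4}\mathcal D^{1/8}\JJ^{-1/4}$. The operator $\QQ$ is real, symmetric and invertible. By Seeley's theorem on powers of elliptic operators it is pseudodifferential, with principal symbol $\JJ^{-1/2}|\xi|_\gamma^{1/4}$. Set
\[
P_1=\QQ G\QQ,\qquad P_2=\QQ^{-1}(\mathcal L+\mathfrak a)\QQ^{-1},\qquad\mathcal T=(\partial_t\QQ)\QQ^{-1}-\QQ\dv(V\QQ^{-1}\,\cdot\,).
\]
Both $P_1$ and $P_2$ are symmetric, with symbol $|\xi|_\gamma^{3/2}$ modulo order $1/2$. By \eqref{lin}, the function $W_0=\QQ\zeta+i\QQ^{-1}\psi$ solves $\partial_tW_0=-iPW_0+\mathcal R\overline{W_0}$, where
\[
P=\tfrac12(P_1+P_2)+\tfrac i2(\mathcal T-\mathcal T^*),\qquad\mathcal R=\tfrac i2(P_1-P_2)+\tfrac12(\mathcal T+\mathcal T^*).
\]
Thus $P$ is as claimed, and $\mathcal R$ has order $1/2$.

For an operator $S$ write $\overline Sf=\overline{S\overline f}$. The function $W=W_0+S\overline{W_0}$ satisfies
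\[
\partial_tW=(-iP+S\overline{\mathcal R})W+\big(iPS+iS\overline P+\mathcal R+\partial_tS-S\overline{\mathcal R}S\big)\overline{W_0}.
\]
The map $S\mapsto iPS+iS\overline P$ multiplies principal symbols by $2i|\xi|_\gamma^{3/2}$. We can therefore solve successively for the homogeneous terms of an operator $S$ of order $-1$ that makes the last bracket smoothing. After cutting off low frequencies we have $\|S\|_{L^2\to L^2}\leq1/2$, and then $W_0=(1-S\overline S)^{-1}(W-S\overline W)$. This gives \eqref{eqW} with $\mathcal R'=S\overline{\mathcal R}$. The bounds \eqref{equiv} follow from the principal symbol of $\QQ$ and G\aa rding's inequality.

The principal symbols of $P$ and $\mathcal D$ Poisson commute. Hence $[\partial_t+iP,\mathcal D^{r/2}]$ has order $r$, and the $H^r$ bounds follow by differentiating $\|\mathcal D^{r/2}W\|_{L^2}^2$.
\end{proof}

Given a planar solution $u_0$, we always express $W$ in its coordinates \eqref{defX}, as a half-density. This is a time-dependent unitary change of unknown. The lemma remains valid, with $\gamma$ written in the coordinates $X$ and $V$ replaced by $\widetilde V=\partial_tX+V\cdot\nabla X$. The constant $C_*$ now depends also on $\sup|\partial_1h_0|$.

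\subsection{Short waves on a planar solution}
Let $u_0$ be a smooth planar solution, and set $\ft(t)=\int_0^tL^{-3/2}\,dt'$.

\begin{lemma}\label{wkb}
There are smooth real functions $f_0,f_1$ of $(t,X_1)$ and $e_1,e_2$ of $t$ with the following property. Put
\[
\Phi_q:=qX_1+q^{1/2}f_1+f_0-q^{3/2}\ft-qe_2-q^{1/2}e_1 .
\]
For each $l\in\Z$ and all large integers $q$, the system linearized at $u_0$ has a complex solution of transverse frequency $l$,
\[
w_{q,l}=e^{i\Phi_q+ilX_2}\big(q^{-1}a_{q,l},\,q^{-1/2}a'_{q,l}\big)+O(q^{-\infty}).
\]
The amplitudes have asymptotic expansions in nonnegative powers of $q^{-1/2}$, in $C^\infty([0,T]\times\T)$. The leading term of $a_{q,l}$ is the product of a positive function and a nowhere vanishing function of $t$.
\end{lemma}

\begin{proof}
On functions of transverse frequency $l$, the operator $P+i\mathcal R'$ has the symbol
\[
L^{-3/2}\xi_1^{3/2}+c_1\xi_1+c_2\xi_1^{1/2}+O(1),\qquad\xi_1\to+\infty .
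\]
The functions $c_1,c_2$ of $(t,X_1)$ are real, because $P$ is symmetric and its principal symbol is independent of $X$. They do not depend on $l$, because this principal symbol is even in $\xi_2$.

Write $D=-i\partial$, and use primes for $X_1$ derivatives. Conjugating $D_t+P+i\mathcal R'$ by $e^{i\Phi_q}$ gives
\[
\begin{split}
q\big(\tfrac32L^{-3/2}f_1'+c_1-\dot e_2\big)&+q^{1/2}\big(\tfrac32L^{-3/2}(D_{X_1}+f_0')+\partial_tf_1+\tfrac38L^{-3/2}(f_1')^2+c_1f_1'+c_2-\dot e_1\big)\\
&+D_t+\mathcal P_0+q^{-1/2}\mathcal P_1+\cdots,
\end{split}
\]
where the $\mathcal P_j$ are differential operators in $X_1$. Choose $\dot e_2$ to be the mean of $c_1$, and then $f_1$ so that the first bracket vanishes. In the same way choose $e_1$ and $f_0$ so that the second bracket reduces to $\frac32L^{-3/2}D_{X_1}$.

An amplitude $\sum q^{-j/2}a_j$ must then satisfy $D_{X_1}a_0=0$ and
\[
\tfrac32L^{-3/2}D_{X_1}a_{j+1}=-(D_t+\mathcal P_0)a_j-\mathcal P_1a_{j-1}-\dots-\mathcal P_ja_0 .
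\]
The solvability condition for this equation is a linear ODE for the mean of $a_j$. For $j=0$ the ODE is homogeneous, so $a_0(t)\neq0$ if $a_0(0)=1$.

By Borel summation we obtain a function $W$ such that both $W$ and $iW$ solve \eqref{eqW} up to $O(q^{-\infty})$. Hence $q^{-3/4}\mathcal EW$ is an approximate complex solution of the required form. The energy estimates turn it into an exact one.
\end{proof}

\section{Control of the resonant coefficients}\label{S4}

Let $u_0$ be planar, let $n\in\mathcal N$, and let $w=(\zeta,\widetilde\phi)$ be a complex solution of the system linearized at $u_0$, with transverse frequency $n_2$. Define
\begin{equation}\label{defb}
b_n[w](t):=\frac1{4\pi^2}\int_{\T^2}\zeta\,\partial_{X_1}^2h_0\,e^{-in\cdot X}\,dX=\frac L{4\pi^2}\int_{\T^2}\zeta\,\frac{\partial_1^2h_0}{\JJ^3}\,e^{-in\cdot X}\,dx .
\end{equation}
We will see in Section \ref{S5} that $b_n[w]$ measures the resonant harmonic that $w$ creates in the metric. After a small planar change of $u_0$, its modulus can be given almost any shape.

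\begin{lemma}\label{approx}
Let $u_0$ be a smooth planar solution on $[0,T]$. Let $\mathcal F\subset C^\infty[0,T]$ be a finite set of functions vanishing at $t=0$, and let $r\geq0$ and $\delta'>0$. There are a smooth planar solution $u_0'$, within $\delta'$ of $u_0$ in $C^1([0,T]:\HH^r)$, and smooth real functions $\varsigma_n(t)$, with the following property. For every $n\in\mathcal N$ and $f\in\mathcal F$, the system linearized at $u_0'$ has a solution $w$ of transverse frequency $n_2$ with
\[
\|e^{i\varsigma_n}b_n[w]-f\|_{C^1[0,T]}\leq\delta'.
\]
Here $b_n$ is computed from $u_0'$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $v$ and $w$ solve the system linearized at $u_0$, with $v$ real and planar and $w$ of transverse frequency $n_2$. Let $u_0^\alpha$ be the solution of \eqref{WW} with data $u_0(0)+\alpha v(0)$. Let $w^\alpha$ solve the system linearized at $u_0^\alpha$, with data $w(0)$. Then
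\[
\partial_\alpha b_n[w^\alpha]\big|_{\alpha=0}=I(v,w)+II(v,w),
\]
where $I$ comes from varying $h_0$ in the last expression in \eqref{defb}, and $II$ from varying $\zeta$. We extend both forms bilinearly to complex $v$.

The form $I$ is the sum of
\begin{equation}\label{Imain}
\frac L{4\pi^2}\int_{\T^2}\zeta_w\,\partial_1^2\zeta_v\,\JJ^{-3}e^{-in\cdot X}\,dx
\end{equation}
and of similar terms in which $\partial_1^2$ is replaced by a pseudodifferential operator of order at most $1$.

The derivative $\partial_\alpha w^\alpha|_{\alpha=0}$ solves the linearized system with zero data and source $\mathcal X''(u_0)[v,w]$. By duality, and since $\mathcal X$ is the symplectic gradient of $\mathcal H$,
\[
II(v,w)(t)=\int_0^t\mathcal H'''(u_0(t'))\big[v(t'),w(t'),Y(t',t)\big]\,dt'.
\]
Here $Y$ comes from the adjoint flow applied to the test function in \eqref{defb}. It is smooth in all variables and does not depend on $v,w$. From \eqref{lin} we read off
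\[
\mathcal H''(u)[w,w]=\int\psi\,G\psi+2\zeta\,V\cdot\nabla\psi+\zeta(\mathcal L+g+V\cdot\nabla B)\zeta\,dx .
\]
Differentiate this in $u$, in the direction $Y$. We see that $\mathcal H'''[\,\cdot,\cdot\,,Y]$ is given by a matrix of pseudodifferential operators. Its $\zeta\zeta$ entry has order $2$, and its other entries have order $1$.

\textbf{Step 2.} Fix $\Delta>0$ such that $\frac32n_1\Delta\,\ft(T)<2\pi$ for all $n\in\mathcal N$. For $j$ in a finite set of integers, to be chosen, let
\[
q_j=\lfloor(q^{1/2}+j\Delta)^2\rfloor,\qquad v_j=w_{q_j,0},\qquad w_j=w_{q_j+n_1,n_2}.
\]
Consider a pair $(v_i,w_j)$, or a pair $(\overline{v_i},w_j)$ with $i\neq j$. The $X_1$ derivative of its total phase has size at least $cq^{1/2}$, so $I$ and $II$ are $O(q^{-\infty})$ in $C^1$.

For the remaining pairs put $\Omega=\frac32n_1q^{1/2}$ and $E_j(t)=\exp(-\frac32in_1j\Delta\,\ft(t))$. We have
\[
\Phi_{q_j+n_1}-\Phi_{q_j}=n_1X_1-\Omega\ft-\tfrac32n_1j\Delta\,\ft-n_1e_2+O(q^{-1/2}).
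\]
Lemma \ref{wkb} now gives the following limits in $C^\infty$, as $q\to\infty$:
\begin{equation}\label{beats}
e^{i\Omega\ft}I(\overline{v_j},w_j)\to c_nE_j,\qquad e^{i\Omega\ft(t')}\mathcal H'''[\overline{v_j},w_j,Y]\to d_n(t',t)E_j(t').
\end{equation}
The functions $c_n(t)$ and $d_n(t',t)$ are smooth and independent of $j$. Moreover $c_n$ never vanishes. Indeed, only \eqref{Imain} contributes to it, and the leading part of the integrand in \eqref{Imain} is a positive function times a nonzero function of $t$.

\textbf{Step 3.} By the choice of $\Delta$, the finite sums $F=\sum z_jE_j$ are dense in $C^1[0,T]$. For each $n$ and $f$ choose such a sum with
\[
F(0)=0,\qquad\|c_nF-f\|_{C^1}\leq\delta'/2 .
\]
Use one finite set of indices for all $n$ and $f$, and put $v=\sum(v_j+\overline{v_j})$ and $w=\sum z_jw_j$. The mean of $\zeta_v$ is $O(q^{-\infty})$, and we remove it by correcting $v$ by that amount.

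By \eqref{beats}, $e^{i\Omega\ft}I(v,w)\to c_nF$. Also, up to $O(q^{-\infty})$,
\[
II(v,w)(t)=\int_0^te^{-i\Omega\ft(t')}H_q(t',t)\,dt',\qquad H_q\to d_n(t',t)F(t')\quad\text{in }C^\infty .
\]
Integrate by parts twice in $t'$, and multiply by $e^{i\Omega\ft(t)}$. Every term is $O(\Omega^{-1})$ in $C^1$, except for the first boundary term at $t'=0$. That term is $O(\|H_q(0,\cdot)\|_{C^1})$, which tends to $0$ because $F(0)=0$. Thus $e^{i\Omega\ft}II(v,w)\to0$ in $C^1$.

Finally take $\alpha=q^{-M_0}$. At $\alpha=0$ we have $b_n[w]=O(q^{-\infty})$. By (L2) and Taylor's formula,
\[
\alpha^{-1}b_n[w^\alpha]=I(v,w)+II(v,w)+O(\alpha q^C)\qquad\text{in }C^1,
\]
with $C$ independent of $M_0$. If $M_0$ and then $q$ are large, the lemma holds with $u_0'=u_0^\alpha$, $\varsigma_n=\Omega\ft$, and the solutions $\alpha^{-1}w^\alpha$.
\end{proof}

\begin{lemma}\label{exact}
For each $n\in\mathcal N$ let $\mathcal T_n\subset(0,T)$ be a finite set. There are $\delta_1>0$ and smooth planar solutions $u_0'$, arbitrarily close to $u_0$ in $C^1([0,T]:\HH^s)$, with the following properties. Let $\mathcal T_n'$ be obtained by moving each point of $\mathcal T_n$ by at most $\delta_1$. Then, for the system linearized at $u_0'$:

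(i) The values of $b_n[w]$ and $\partial_tb_n[w]$ on $\mathcal T_n'$ can be prescribed arbitrarily.

(ii) There are solutions $w$ such that $b_n[w]$ vanishes on $\mathcal T_n'$ and nowhere else in its convex hull, and such that the derivatives at these zeros are arbitrarily close to any prescribed nonzero numbers.
\end{lemma}

\begin{proof}
Let $\mathcal F$ contain, for each $n$, a basis for the interpolation of values and first derivatives on $\mathcal T_n$, and also the function $f_*=t\prod_{t'\in\mathcal T_n}(t-t')$. Apply Lemma \ref{approx}. If $\delta_1$ and $\delta'$ are small, the interpolation matrix of the resulting functions $e^{i\varsigma_n}b_n[w]$ on $\mathcal T_n'$ is close to the identity. This proves (i).

Use this matrix to correct the approximation of $f_*$ so that it vanishes on $\mathcal T_n'$. We obtain $b_*=b_n[w_*]$ with $e^{i\varsigma_n}b_*$ close to $f_*$ in $C^1$. So $b_*$ has simple zeros on $\mathcal T_n'$ and no other zeros in its convex hull.

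By (i), choose $b=b_n[w]$ vanishing on $\mathcal T_n'$, with the prescribed derivatives. The quotient $b/b_*$ is a smooth curve in $\mathbb C$, so its image has measure zero. If $z$ is small and outside this image, then $w-zw_*$ satisfies (ii).
\end{proof}

\section{Phase space estimates I: setup and normal form}\label{S5}

\subsection{Setup}
We begin the proof of Proposition \ref{MainProp}. Take the path given by Lemma \ref{path}. For $n=k_\pm$ and $n=2k_\pm$, let $\mathcal T_n$ be the set of endpoints of the trapped intervals of type $\pm$. For $n=k_++k_-$, let $\mathcal T_n$ be the set of times at which $\omega^*=\omega_0$.

By Lemma \ref{exact} and the last part of Lemma \ref{path}, we may replace $u_0$ by a smooth planar solution within $\rho'/2$ of it, and the path by a nearby one, so that (i) and (ii) of Lemma \ref{exact} hold at the corresponding times. We keep the notation $u_0$, $\xi^*$, $\mathcal T_n$. These objects are now fixed.

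The \emph{controls} are solutions $w_n^{(1)}$, for $n\in\{k_+,k_-\}$, and $w_n^{(2)}$, for $n\in\mathcal N$, of the system linearized at $u_0$, with transverse frequencies $n_2$. They are chosen in Section \ref{S6}, independently of $\eta$. Let $u^\eta$ be the solution with data
\[
u^\eta(0)=u_0(0)+\eta w^{(1)}(0)+\eta^2w^{(2)}(0),\qquad w^{(i)}:=2\Re\sum_nw_n^{(i)} .
\]
For small $\eta$ it exists on $[0,T]$ and is smooth in $\eta$, by (L2).

Let $N\geq3$ be a large absolute constant, fixed after Lemma \ref{tube}, and set $\hbar=\eta^{2N}$. Let $P^\eta$ be the operator of Lemma \ref{scalar} for $u^\eta$, written in the coordinates \eqref{defX} of $u_0$. At frequencies $\xi/\hbar$ with $|\xi|\approx1$, the symbol of $\hbar^{3/2}P^\eta$ is $p+O(\hbar)$, where
\[
p:=|\xi|_{\gamma^\eta}^{3/2}+\eta^N\widetilde V^\eta\cdot\xi=p_0+\eta p_1+\dots+\eta^{2N}p_{2N}+O(\eta^{2N+1}).
\]
Rays therefore follow the Hamiltonian $\eta^{-N}p$.

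The system is invariant under translations in $x_2$. So $p_j$ is a trigonometric polynomial in $X_2$ of degree at most $j(Q+1)$, and $p_1$ contains only the transverse frequencies $\pm Q$ and $\pm(Q+1)$.

Let $\zeta$ be the first component of $w^{(1)}$, and let $\mathcal V=\ell^{-1}\xi_1\partial_{X_1}+\xi_2\partial_{X_2}$. Since $\partial_\eta\gamma^\eta|_{\eta=0}=2\,dh_0\,d\zeta$, we have
\[
p_1=-\tfrac32\,p_0^{-1/3}(\mathcal Vh_0)(\mathcal V\zeta).
\]
When $\omega=\omega_n$ we have $\mathcal Ve^{-in\cdot X}=0$. Integrating by parts, we find that for $n=k_\pm$ the $n$-th Fourier coefficient of $p_1$ on the resonance is
\begin{equation}\label{p1}
\mathfrak c(t,\xi)\,b_n[w_n^{(1)}](t),\qquad\mathfrak c:=\tfrac32\,p_0^{-1/3}\ell^{-2}\xi_1^2>0 .
\end{equation}
The control $w^{(2)}$ enters $p_2$ through the same linear expression.

\subsection{The normal form}
Let $\mathfrak R$ be the set of rationals in $[1/2,2]$ with denominator at most $2N(Q+1)$. For $d_0>0$, call \emph{zones} the components of the set $\{t:\mathrm{dist}(\omega^*(t),\mathfrak R)\leq3d_0\}$. Since the path is admissible, we can fix $d_0$ so small that:
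\begin{itemize}
\item distinct elements of $\mathfrak R$ are more than $10d_0$ apart, and $0$ and $T'$ lie in no zone;
\item in each zone, the set where $\omega^*\in\mathfrak R$ is either a single time (a \emph{crossing zone}) or a trapped interval (a \emph{trapping zone});
\item $\dot\ell\neq0$ at all times of a zone that belong to a free interval.
\end{itemize}
There are finitely many zones, and they do not depend on the controls. Let $\varphi$ be a smooth cutoff supported in $[-2,2]$ and equal to $1$ on $[-1,1]$.

\begin{lemma}\label{nf}
There are symplectic maps $\Psi_t$ of $\T^2\times\R^2$, smooth in $(t,\eta)$ and equal to the identity for $\eta=0$ and for large $|\xi|$, with the following property. In a fixed neighborhood of the path, the change of variables $\Psi_t$ transforms the Hamiltonian $\eta^{-N}p$ into $\eta^{-N}(Z+O(\eta^{2N+1}))$, where
\[
Z=p_0+\sum_{j=1}^{2N}\eta^j\Big[Z_{j,0}(t,\xi)+\sum_n\varphi\Big(\frac{\omega-\omega_n}{d_0}\Big)Z_{j,n}(t,\xi)\,e^{in\cdot X}\Big].
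\]
The inner sum is finite and contains only vectors with $\omega_n\in\mathfrak R\cap[\omega_-,\omega_+]$. For $n\neq0$, the function $Z_{j,n}$ is constant in the direction $n$. Moreover:

(i) $Z_{1,n}=0$ unless $\pm n\in\{k_+,k_-\}$, and $Z_{2,n}=0$ unless $\pm n\in\mathcal N\cup\{0\}$.

(ii) When $\omega=\omega_n$ we have $Z_{1,n}=\mathfrak c\,b_n[w_n^{(1)}]$ for $n=k_\pm$. For $n\in\mathcal N$, the difference $Z_{2,n}-\mathfrak c\,b_n[w_n^{(2)}]$ on $\{\omega=\omega_n\}$ does not depend on $w^{(2)}$.
\end{lemma}

\begin{proof}
We work where $\omega\in[\omega_--4d_0,\omega_++4d_0]$ and $\xi$ is in a compact set. Suppose that the terms of order less than $j$ have been normalized, and that the coefficient of $\eta^i$ has degree at most $i(Q+1)$ in $X_2$, for every $i$. Let $\sum f_n(t,\xi)e^{in\cdot X}$ be the coefficient of $\eta^j$.

Set $Z_{j,0}=f_0$. If $\omega_n\in[\omega_-,\omega_+]$, set $Z_{j,n}(t,\xi)=f_n(t,\xi')$, where $\xi'$ is the point of the line $\xi+\R n$ at which $\omega=\omega_n$. Subtract these terms, with their cutoffs. By \eqref{res}, each remaining coefficient is smoothly divisible by $n\cdot\nabla_\xi p_0$. Also $|n\cdot\nabla_\xi p_0|\gtrsim|n_1|$ for large $n_1$, since $n_2$ is bounded. The remainder is therefore equal to $-\{p_0,\chi_j\}$ for a smooth real function $\chi_j$ of the same degree in $X_2$.

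Composing with the time-one flow of $\eta^j\chi_j$, cut off in $\xi$, removes this remainder. Only terms of higher order are changed, since the time dependence of $\chi_j$ first contributes at order $\eta^{N+j}$. The bound on the degrees is preserved. After $2N$ steps we obtain $Z$.

Part (i) follows from \eqref{farey}. Part (ii) follows from \eqref{p1}, because the first step does not involve $w^{(2)}$ and the numbers $|n_2|$, $n\in\mathcal N$, are distinct.
\end{proof}

\subsection{The phase space measure}
For $z=(X^0,\xi^0)\in\T^2\times\R^2$ consider the coherent state
\[
\mathfrak e_z(X)=c_\hbar\sum_{j\in\Z^2}e^{-|\hbar j-\xi^0|^2/(2\hbar)}e^{ij\cdot(X-X^0)}.
\]
We choose $c_\hbar$ so that $(2\pi\hbar)^{-2}\int|\langle f,\mathfrak e_z\rangle|^2dz=\|f\|_{L^2}^2$ for all $f$. Then $\|\mathfrak e_z\|_{L^2}=1+O(\hbar^\infty)$.

Let $\mathcal U(t)$ be the unitary flow of $\partial_t+iP^\eta$. Let $\mathfrak m$ be normalized Lebesgue measure on the set $\Psi_0(\{|\xi-\xi^*(0)|\leq\eta\})$, which has volume $4\pi^3\eta^2$. Define
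\[
d\widetilde\nu_t(z):=(2\pi\hbar)^{-2}\Big(\int|\langle\mathcal U(t)\mathfrak e_{z'},\mathfrak e_z\rangle|^2\,d\mathfrak m(z')\Big)dz,\qquad\nu_t:=(\Psi_t^{-1})_*\widetilde\nu_t .
\]
These positive measures have mass $1+o(1)$. Bound $d\mathfrak m$ by $(4\pi^3\eta^2)^{-1}dz'$ and use the unitarity of $\mathcal U$. Since $\Psi_t$ preserves volume, we obtain the basic density bound
\begin{equation}\label{dens}
d\nu_t\leq\eta^{-2}\,dX\,d\xi .
\end{equation}

Given $C_0\geq1$, call a family of functions $F(t,X,\xi)$ \emph{tempered} if it is supported in the neighborhood of the path in Lemma \ref{nf}, and
\[
|\partial^\alpha F|\leq C_\alpha\,\eta^{-C_0(1+|\alpha|)}\qquad\text{for all }\alpha .
\]

\begin{lemma}\label{liou}
If $N\geq5C_0$ and $F$ is tempered, then uniformly in $t_1,t_2$,
\[
\nu_{t_2}(F(t_2))-\nu_{t_1}(F(t_1))=\int_{t_1}^{t_2}\nu_t\big(\partial_tF+\eta^{-N}\{Z,F\}\big)\,dt+O(\eta^{N-4C_0}).
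\]
\end{lemma}

\begin{proof}
The function $\widetilde F=F\circ\Psi_t^{-1}$ satisfies the same bounds as $F$. Each derivative costs $\eta^{-C_0}\leq\hbar^{-1/10}$, so the semiclassical calculus in the classes $S_\delta$, $\delta<1/2$, applies; see \cite[Chapters 4 and 5]{Zw}. Let $\Op$ denote semiclassical Weyl quantization. In operator norm on $L^2$,
\[
i[P^\eta,\Op\widetilde F]=\eta^{-N}\Op\{p,\widetilde F\}+O(\hbar^{1/2}\eta^{-3C_0}).
\]
Quantization by coherent states is Weyl quantization of the symbol convolved with a Gaussian of width $\hbar^{1/2}$. Hence
\[
\widetilde\nu_t(\widetilde F)=\int\langle(\Op\widetilde F)\,\mathcal U(t)\mathfrak e_z,\mathcal U(t)\mathfrak e_z\rangle\,d\mathfrak m(z)+O(\hbar\eta^{-3C_0}).
\]
The same formula holds for $\partial_t\widetilde F+\eta^{-N}\{p,\widetilde F\}$, with error $O(\hbar\eta^{-N-4C_0})$.

Differentiate the integral on the right in $t$, and use these formulas. This proves the identity for $\widetilde\nu_t$, $\widetilde F$ and $p$. Now change variables by $\Psi_t$. The remainder in Lemma \ref{nf} contributes $O(\eta^{N+1-2C_0})$.
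\end{proof}

We measure concentration near the path by
\[
\fp(t,R):=\liminf_{\eta\to0}\ \nu_t\big(\{|\xi-\xi^*(t)|\leq R\eta\}\big).
\]
Since $\hbar^{1/2}\ll\eta$, we have $\fp(0,2)=1$. The next section proves the following.

\begin{proposition}\label{transport}
The controls can be chosen so that $\fp(T',R)\geq1/2$ for some $R<\infty$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{MainProp}]
We have $\Psi_{T'}=\mathrm{Id}+O(\eta)$. So for small $\eta$ the measure $\widetilde\nu_{T'}$ gives mass at least $1/3$ to the set $\{|\xi|\geq|\xi^*(T')|/2\}$. Its $\xi$-marginal is the $\mathfrak m$-average of the Fourier distributions of the states $\mathcal U(T')\mathfrak e_z$, convolved with a Gaussian of width $\hbar^{1/2}$. Hence there is $z$ in the support of $\mathfrak m$ such that the modes with $|\hbar j|\geq|\xi^*(T')|/4$ carry at least $1/4$ of the squared $L^2$ norm of $\mathcal U(T')\mathfrak e_z$.

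Let $W$ solve \eqref{eqW} with $W(0)=\hbar^{s+3/4}\mathfrak e_z$. By Lemma \ref{scalar}, $\|W(t)\|_{H^r}\lesssim\hbar^{s+3/4-r}$ for all real $r$. The right-hand side of \eqref{eqW} has order $-1/2$, so
\[
\|W(T')-\mathcal U(T')W(0)\|_{L^2}\lesssim\hbar^{s+5/4}.
\]
Therefore, for small $\eta$,
\[
\|W(0)\|_{H^{s+3/4}}\leq2,\qquad\|W(T')\|_{H^{s+3/4}}\geq\tfrac13\big(|\xi^*(T')|/4\big)^{s+3/4},
\]
while the $H^{s+1/2}$ norms tend to $0$.

Let $w^\eta=(3C_*)^{-1}(\mathcal EW+\overline{\mathcal EW})$. The mean of its first component is $O(\hbar^\infty)$, and we remove it by a correction of that size. The bounds \eqref{mp} now follow from \eqref{equiv} and \eqref{gain}.
\end{proof}

\section{Phase space estimates II: capture and release}\label{S6}

Outside the zones, $\xi^*$ is locally constant and $Z$ does not depend on $X$ near the path. Lemma \ref{liou}, applied to a function of $(\xi-\xi^*)/\eta$, gives
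\begin{equation}\label{free}
\fp(t_2,R+1)\geq\fp(t_1,R)\qquad\text{if }(t_1,t_2)\text{ meets no zone.}
\end{equation}

Fix a zone. Let $n$ be a primitive vector with the corresponding slope, with $n=k_\pm$ in a trapping zone. Complete it to a basis $(n,n')$ of $\Z^2$, and use the symplectic coordinates
\[
y=n\cdot X,\qquad y'=n'\cdot X,\qquad\xi=\theta n+Jn'.
\]
Write $\theta^*(t)$ and $J^*$ for the coordinates of the path; $J^*$ is constant in the zone. Near the path we have $Z=Z(t,y,\theta,J)$, and at the two ends of the zone $Z$ does not depend on $y$. Where the cutoff equals $1$,
\begin{equation}\label{pend}
Z=\overline Z(t,\theta,J)+\eta\,U(t,y,J),\qquad\overline Z=p_0+O(\eta^2),
\end{equation}
where $\overline Z$ denotes the mean in $y$. Since $p_0$ is strictly convex, $\overline Z$ has a nondegenerate minimum $\theta_c(t,J)$ in $\theta$. It lies within $O(\eta^2)$ of the resonance.

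\subsection{Adiabatic barriers}
For fixed $(t,J)$, a \emph{regular curve} is a closed level curve of $Z$ in the cylinder $(y,\theta)$, lying near the path, of one of the following two types.
\begin{itemize}
\item[(a)] A graph over $y\in\T$ on which $|\partial_\theta Z|\geq\eta^2$. Its \emph{action} is the mean value of $\theta$.
\item[(b)] A curve that is star-shaped about a point $(y_c,\theta_c)$, on which
\[
(y-y_c)\partial_yZ+(\theta-\theta_c)\partial_\theta Z\geq\eta^3 .
\]
Here $y_c(t,J)$ has derivatives of each order $j\geq1$ of size $O(\eta^{-j})$. The \emph{action} is the enclosed area divided by $2\pi$.
\end{itemize}
A \emph{tube} is a family of sets
\[
\mathcal D_t=\{|J-J^*|\leq R\eta,\ (y,\theta)\in D_{t,J}\},\qquad t_1\leq t\leq t_2 .
\]
Here $D_{t,J}$ is the annulus between two curves of type (a), or the disc bounded by a curve of type (b). The curves vary continuously, and their actions are independent of $t$ and uniformly smooth in $J$. The times $t_1,t_2$ may depend on $\eta$.

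\begin{lemma}\label{tube}
If $N$ is a sufficiently large absolute constant, then $\nu_{t_2}(\mathcal D_{t_2})-\nu_{t_1}(\mathcal D_{t_1})\to0$ as $\eta\to0$, for every tube.
\end{lemma}

\begin{proof}
Each boundary curve is a graph over an angle, either $y$ or the polar angle about the center. The function $Z$ is bounded in $C^\infty$, and its derivative across the curve is at least a fixed power of $\eta$. By the implicit function theorem, the nearby level curves are graphs too, and they can be labeled by their action $\mathcal A$. This holds for actions within $\eta^{C_1}$ of the given one, where $C_1\geq3$ is an absolute constant. In this layer each derivative of $\mathcal A(t,y,\theta,J)$, and of the graphs, costs a fixed power of $\eta^{-1}$. None of these exponents depends on $N$.

Let $F$ be the indicator function of $\mathcal D_t$, smoothed at the scale $\eta^{C_1}$ in the variables $\mathcal A$ and $J$. By \eqref{dens}, $\nu_t(F)-\nu_t(\mathcal D_t)=O(\eta^{C_1-2})$. Clearly $\{Z,F\}=0$.

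The area bounded by a curve of given action is independent of $t$; in case (a) we measure it from a fixed circle $\theta=\mathrm{const}$. Differentiating this area in $t$, we see that $\partial_t\mathcal A$ has integral zero over each period of the frozen flow of $Z(t,\cdot)$. The same is then true of $\partial_tF$.

Let $F_1$ be the primitive of $\partial_tF$ along these periodic orbits, starting at angle $0$. Then $\{Z,F_1\}=\partial_tF$. Writing the primitive as an integral over the angle shows that $F$ and $F_1$ are tempered, with an absolute exponent $C_0$. Finally,
\[
\big(\partial_t+\eta^{-N}\{Z,\cdot\}\big)(F-\eta^NF_1)=-\eta^N\partial_tF_1=O(\eta^{N-2C_0}).
\]
The claim follows from Lemma \ref{liou} when $N\geq5C_0$.
\end{proof}

We fix such an integer $N$.

\subsection{Conditions on the controls}
Let $t_*$ be a transition time or a crossing time. At the point $(t_*,\xi^*(t_*))$ set
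\[
M:=\partial_\theta^2p_0>0,\qquad a:=-\partial_t\partial_\theta p_0/M .
\]
The number $a$ is the speed of the resonance, and $a\neq0$ because $\dot\ell(t_*)\neq0$. Our first condition is:
\begin{itemize}
\item[(C1)] The function $b_{k_\pm}[w_{k_\pm}^{(1)}]$ has simple zeros at the endpoints of each trapped interval of type $\pm$, and no zeros inside it.
\end{itemize}
Then $Z_{1,n}(t_*,\cdot)\equiv0$ at a transition time, by Lemma \ref{nf}. At such a time we define
\begin{equation}\label{Gamma}
\beta:=\partial_tZ_{1,n}(t_*,\xi^*(t_*))\neq0,\qquad\lambda:=\frac{8|\beta|}{\pi^2Ma^2},\qquad\Gamma:=|a|\lambda .
\end{equation}
Thus $\Gamma$ is a positive multiple of $|\partial_tb_n[w_n^{(1)}](t_*)|$, by a factor that does not depend on the controls. The other two conditions are imposed at the points $(t_*,\xi^*(t_*))$:
\begin{itemize}
\item[(C2)] At each transition time, $Z_{2,2n}=0$ and $Z_{2,n}=2\lambda\beta$.
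\item[(C3)] At each time when $\omega^*=\omega_0$, we have $Z_{2,k_++k_-}=0$.
\end{itemize}
By Lemma \ref{exact} (ii), we can choose $w^{(1)}$ so that (C1) holds and the numbers $\Gamma$ are within a factor $2$ of any prescribed positive values. By Lemma \ref{exact} (i) and Lemma \ref{nf} (ii), we can then choose $w^{(2)}$ so that (C2) and (C3) hold. We assume (C1)--(C3) from now on.

\subsection{Regular curves}
Throughout this subsection $|J-J^*|\leq R\eta$ for a fixed $R$. We treat first the times that are far from the transitions and crossings, on the scale $\eta$.

\begin{lemma}\label{far}
For every $R'\geq1$ there is $R''$ such that the following holds for small $\eta$. Let $t$ be a time in a zone, at distance $d\geq R''\eta$ from the transition or crossing times of that zone.

(i) If $t$ is in a free interval, there is a regular curve of type (a) with any action $\mathcal A$ such that $|\mathcal A-\theta^*(t)|\leq R'\eta$.

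(ii) If $t$ is in a trapped interval, there is a regular curve of type (b) around the minimum of $Z$, with any action $\mathcal A\in[\eta/R',R'\eta]$.
\end{lemma}

\begin{proof}
(i) By (C1), $Z-\overline Z=O(\eta d+\eta^2)=O(\eta d)$. The $\theta$ derivative of this difference vanishes where \eqref{pend} holds. Elsewhere it is $O(\eta)$, and there $d\gtrsim1$.

Since $\dot\ell\neq0$, we have $|\partial_\theta p_0|\gtrsim d$ on the path. So for any given $C$, we have $|\partial_\theta Z|\gtrsim d$ in the strip $|\theta-\theta^*|\leq C\eta$ once $R''$ is large, with an implied constant independent of $C$. The level curves through the middle half of the strip are then graphs of oscillation $O(\eta)$, provided $C$ is large. Their actions vary continuously and cover the required range.

(ii) By (C1), $|Z_{1,n}|\approx d$, and in $C^2(\T)$ we have
\[
U=2|Z_{1,n}|\big(\cos(y+\arg Z_{1,n})+O(\eta/d)\big).
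\]
For large $R''$ this has a unique minimum $y_c$, which is nondegenerate and satisfies the derivative bounds in (b). For $|y-y_c|\leq1$, both $Z-\min Z$ and the radial derivative in (b) are comparable to
\[
(\theta-\theta_c)^2+\eta d\,(y-y_c)^2 .
\]
A curve with action of size $\eta$ lies at a level $Z-\min Z\approx\eta(\eta d)^{1/2}\geq\eta^2$. On it we have $|y-y_c|\lesssim(\eta/d)^{1/4}$, which is less than $1$ for large $R''$. So the curve is regular.
\end{proof}

Near a transition time $t_*$ we use the variables $(\tau,\vartheta)$ defined by
\begin{equation}\label{scale}
t=t_*+\eta\lambda(\tau-2),\qquad\theta=\theta_c(t_*,J)+\eta a\lambda(\vartheta-2).
\end{equation}
Then $\theta-\theta_c(t,J)=\eta a\lambda(\vartheta-\tau)+O(\eta^2)$. By (C1) and (C2),
\[
U=2\eta\lambda|\beta|\,\tau\cos(y+\arg\beta)+O(\eta^2).
\]
It follows from \eqref{pend} and \eqref{Gamma} that
\begin{equation}\label{limit}
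\frac{Z-\overline Z(t,\theta_c(t,J),J)}{Ma^2\lambda^2\eta^2}\ \longrightarrow\ \frac12(\vartheta-\tau)^2+\frac{\pi^2}4\,\tau\cos(y+\arg\beta)
\end{equation}
as $\eta\to0$. The convergence holds in $C^\infty$ on compact sets of $(\tau,y,\vartheta)$, uniformly in $J$.

We write $I$ for actions computed in the variables $(y,\vartheta)$. On the two separatrices of the pendulum in \eqref{limit}, the mean values of $\vartheta$ are
\[
S_\pm(\tau)=\tau\pm2\sqrt{|\tau|}.
\]
This pendulum has a graph with each action $I\notin[S_-,S_+]$, and a star-shaped closed curve with each action $0<I<4\sqrt{|\tau|}$. For small $\eta$ these curves persist as regular curves of $Z$, uniformly on compact subsets of those ranges of $(\tau,I)$. For large $|\tau|$ they coincide with the curves of Lemma \ref{far}, since a curve is determined by its action and its position relative to the resonance.

At $\tau=0$ the graphs converge to the circles $\vartheta=I$. We will use the elementary bounds
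\begin{equation}\label{S}
S_+\leq1\ \text{ for }\tau\leq0,\qquad S_+\leq3\ \text{ for }0\leq\tau\leq1,\qquad S_-\geq-1\ \text{ for }\tau\geq0 .
\end{equation}
Finally, consider a subset of $\{|J-J^*|\leq R\eta\}$ whose sections in $(y,\vartheta)$ have area at most $2\pi\mu$. By \eqref{dens}, its $\nu_t$ measure is at most
\begin{equation}\label{mass}
8\pi^2R\,\Gamma\mu .
\end{equation}

\subsection{Passage through the zones}

\begin{lemma}\label{cross}
Let $[t_1,t_2]$ be a crossing zone. For every $R$ there is $R'$, independent of the controls, such that $\fp(t_2,R')\geq\fp(t_1,R)$.
\end{lemma}

\begin{proof}
Let $t_*$ be the crossing time, and put $t=t_*+\eta\tau$ and $\theta=\theta_c(t_*,J)+\eta a\vartheta$. By Lemma \ref{nf} (i) and (C3), we have $\eta U=O(\eta^3)$ for bounded $\tau$. So the rescaled Hamiltonian converges to $\frac12(\vartheta-\tau)^2$. In view of Lemma \ref{far} (i), for any fixed $\mu>0$ the graph with a given action $I$ is regular at all times of the zone with $|\tau-I|\geq\mu$.

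The ball $|\xi-\xi^*|\leq R\eta$ is contained in a set $\{|J-J^*|\leq R_1\eta,\ |\vartheta|\leq R_1\}$, with $R_1\geq1$ independent of the controls. Follow the annulus between the graphs with actions $I=\pm R_1$. At $\tau=I-\mu$, replace the graph with action $I$ by the one with action $I+2\mu$. At $\tau=I+\mu$, change it back. This gives five successive tubes, to which Lemma \ref{tube} applies.

By \eqref{dens}, each of the four replacements changes the measure by $O(\mu)$. At time $t_2$ the graphs are again the circles $\vartheta=\pm R_1$. Letting $\mu\to0$ proves the lemma.
\end{proof}

\begin{lemma}\label{trap}
Let $[t_1,t_2]$ be a trapping zone, with trapped interval $[t_a,t_b]$. For every $R$ and $\mu_0>0$ there are $\Gamma_a^0,\Gamma_b^0,R'>0$, independent of the controls, with the following property. If the numbers \eqref{Gamma} at $t_a$ and $t_b$ are within a factor $2$ of $\Gamma_a^0$ and $\Gamma_b^0$, then
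\[
\fp(t_2,R')\geq\fp(t_1,R)-\mu_0 .
\]
\end{lemma}

\begin{proof}
Call these numbers $\Gamma_a$ and $\Gamma_b$. We have $\theta^*(t_1)=\theta_c(t_a,J^*)+O(\eta^2)$. So for small $\eta$ the ball $|\xi-\xi^*(t_1)|\leq R\eta$ is contained in the set
\[
\{|J-J^*|\leq R_1\eta,\ |\theta-\theta_c(t_a,J)|\leq R_1\eta\},
\]
where $R_1$ is independent of the controls. All tubes below have $|J-J^*|\leq R_1\eta$. We choose
\[
\Gamma_a^0=4R_1,\qquad\Gamma_b^0=\frac{\mu_0}{64\pi^2R_1}.
\]

\textbf{Step 1: capture.} Use the variables \eqref{scale} at $t_a$. Since $\Gamma_a\geq2R_1$, at time $t_1$ the ball lies in the annulus between the graphs with actions $3/2$ and $5/2$. By Lemma \ref{far} (i) and the first bound in \eqref{S}, this annulus forms a tube from time $t_1$ until $\tau=0$.

Fix a small $\mu>0$. At $\tau=0$, enlarge the annulus to the one with boundary actions $-1-\mu$ and $3+\mu$. By the last two bounds in \eqref{S}, the larger annulus forms a tube for $0\leq\tau\leq1$.

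At $\tau=1$ this annulus has area $2\pi(4+2\mu)$, and it contains the island of the pendulum, which has area $8\pi$. Replace the annulus by the disc with action $4-\mu$ inside the island. By \eqref{mass}, the measure lost is at most $24\pi^2R_1\Gamma_a\mu$.

\textbf{Step 2: trapped motion.} In the original variables the disc has action $(4-\mu)\Gamma_a\eta$. Near $t_a$ it persists for $\tau\geq1$, because the action $4\sqrt\tau$ of the island increases. Away from $t_a$ and $t_b$ it persists by Lemma \ref{far} (ii).

In the variables \eqref{scale} at $t_b$, the disc has action $(4-\mu)\Gamma_a/\Gamma_b$. This is less than $4\sqrt{|\tau|}$ for
\[
\tau\leq\tau_1:=-(1+\Gamma_a/\Gamma_b)^2 .
\]
So the disc forms a tube until $\tau=\tau_1$.

\textbf{Step 3: release.} We continue in the variables at $t_b$. Let $I_1=S_-(\tau_1)-1\leq-4$. At $\tau=\tau_1$ the disc lies inside the island, hence inside the annulus with boundary actions $I_1$ and $2$. On $[\tau_1,0]$ the function $S_-$ is increasing and $S_+\leq1$. So this annulus forms a tube until $\tau=0$.

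At $\tau=0$, discard the part between the graphs with actions $-2$ and $2$. By \eqref{mass}, its measure is at most $32\pi^2R_1\Gamma_b\leq\mu_0$. What remains is the annulus with boundary actions $I_1$ and $-2$. By the last bound in \eqref{S} and Lemma \ref{far} (i), it forms a tube until time $t_2$.

At time $t_2$ the graphs are circles $\theta=\mathrm{const}$, and on the annulus
\[
|\theta-\theta_c(t_b,J)|\leq\eta\,\Gamma_b(|I_1|+2).
\]
Since $\theta^*(t_2)=\theta_c(t_b,J^*)+O(\eta^2)$, the final set lies in a ball $|\xi-\xi^*(t_2)|\leq R'\eta$. The radius $R'$ depends only on $R_1$, $\Gamma_a^0$, $\Gamma_b^0$, the solution $u_0$ and the path.

We apply Lemma \ref{tube} to each of the five tubes, and then let $\mu\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transport}]
Let $\mu_0$ be the reciprocal of twice the number of zones. Start with $R=2$ at $t=0$, and go through the zones in order. The bound \eqref{free} and Lemmas \ref{cross} and \ref{trap} determine the successive radii, and the target values $\Gamma^0$ at all transition times. None of these numbers depends on the controls.

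Now choose $w^{(1)}$ so that (C1) holds and each $\Gamma$ is within a factor $2$ of its target. Then choose $w^{(2)}$ so that (C2) and (C3) hold. Since $\fp(0,2)=1$ and each zone costs at most $\mu_0$, we obtain $\fp(T',R)\geq1/2$ for the last radius $R$.
\end{proof}

This completes the proof of Proposition \ref{MainProp}, and hence of Theorems \ref{Main} and \ref{Crit}.

\end{document}
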